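\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\ff}{\mathbb F}
\newcommand{\hh}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Prop}{Prop}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Immersed Lagrangians and proper modules over wrapped Fukaya categories}
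\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An unobstructed, closed, exact, graded, immersed Lagrangian in a Weinstein manifold gives a proper module over the wrapped Fukaya category.
We determine the dimensions in which every proper module with $\zz_2$ coefficients arises in this way, expressing unobstructedness through the partially wrapped category of the Legendrian lift.
In dimensions $4$ to $10$, every proper module is a single immersed Lagrangian, with no local system and no passage to summands.
In dimension $12$, this holds for a module if and only if $c_3$ vanishes on its homology class.
There are counterexamples in all dimensions from $12$ on, and over every field in all dimensions from $32$ on.
\end{abstract}

\tableofcontents

\section{Introduction}
The wrapped Fukaya category $\cW(X)$ of a Weinstein manifold is generated by cocores \cite{CDGG,GPS2}, and its proper modules can be studied by algebra.
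Closed exact Lagrangians give proper modules, but embedded ones are scarce.
This is a principal reason for admitting immersed Lagrangians into the Fukaya category, as was done by Akaho and Joyce \cite{AJ} and, in the exact setting, by Alston and Bao \cite{AB}.
The basic question is whether the enlargement is sufficient: is every proper module an immersed Lagrangian?
Answers have been obtained for special classes of manifolds, most recently for plumbings by Jeong, Karabas and Lee \cite{JKL}.

This paper treats arbitrary Weinstein manifolds, with the $\zz$-gradings and $\zz_2$ coefficients of \cite{AB}.
The answer is yes up to real dimension $10$, and no from dimension $12$ on.
The threshold comes from a coincidence between Lagrangian bordism and the algebraic $K$-theory of the field with two elements, which agree through degree $4$ and differ in degree $5$.

\subsection{Setup and results}
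Let $X$ be a connected Weinstein manifold of finite type and dimension $2n$, with a trivialization of its canonical bundle.
Graded Lagrangians in $X$ are then oriented.
Fix a field $k$.
A module over an $A_\infty$ category is \textit{proper} if its value on each object has finite dimensional total cohomology.
The proper modules form a category denoted by $\Prop$.

A generic exact Lagrangian immersion $\iota:L\to X$ of a closed, possibly disconnected, manifold lifts to an embedded Legendrian $\Lambda\subset X\times\rr$.
Let $\hh=\cc_{\mathrm{Re}\geq0}$.
The contactization $X\times\rr$ is an open subset of the boundary at infinity of the sector $X\times\hh$, so $\Lambda$ can be used as a stop.
Taking the product with an arc parallel to $\partial\hh$ defines a functor $\cW(X)\to\cW(X\times\hh,\Lambda)$.

\begin{definition}\label{dfn:brane}
Let $\cQ(X,\Lambda)=\Prop\cW(X\times\hh,\Lambda)$, and let
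\[
\tot:\cQ(X,\Lambda)\to\Prop\cW(X)
\]
be pullback along this functor.
An object $F\in\cQ(X,\Lambda)$ is \textit{simple} if its value on each linking disc of $\Lambda$ has one dimensional cohomology.
A \textit{brane} is a pair $(\Lambda,F)$ with $F$ simple.
It \textit{represents} the module $\tot F$.
\end{definition}

A simple $F$ determines a grading of $L$, namely the one that puts its values on linking discs in degree $0$.
If $X=T^*B$, a brane is a simple sheaf on $B\times\rr$ which is microsupported on $\Lambda$ and vanishes for $t\ll0$, and $\tot F$ is its restriction to $t\gg0$.
Under the Legendrian surgery formula \cite{EL,AE}, algebras of linking discs correspond to Chekanov--Eliashberg algebras, so $F$ is the counterpart of a bounding cochain.
We do not prove that this dictionary identifies $\tot F$ with the Floer module of the bounding cochain.
The next two theorems are asserted for Definition \ref{dfn:brane}.

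\begin{theorem}[See Section \ref{sec:realization}]\label{thm:low}
Let $k=\zz_2$ and $2\leq n\leq5$.
Then every proper $\cW(X)$-module is represented by a brane on a closed, exact, graded, immersed Lagrangian.
\end{theorem}

The class of a Lagrangian disc in $K_0\cW(X)$ depends only on its dual class in $H^n(X;\zz)$, and this defines a homomorphism $H^n(X;\zz)\to K_0\cW(X)$ \cite{La}.
A proper module $M$ therefore has a class $[M]\in H_n(X;\zz)$, characterized by $[M]\cdot D=\chi(M(D))$ for cocores $D$.

\begin{theorem}[See Section \ref{sec:realization}]\label{thm:six}
Let $k=\zz_2$ and $n=6$.
A proper $\cW(X)$-module $M$ is represented by a brane if and only if $\langle c_3(X),[M]\rangle=0$.
\end{theorem}

The obstruction does occur.
In higher dimensions there is also one which cannot be removed by changing the field.

\begin{theorem}[See Section \ref{sec:cones}]\label{thm:counter}
Suppose that $n\geq6$ and $k=\zz_2$, or that $n\geq16$ and $k$ is any field.
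There are a Weinstein manifold $X^{2n}$ as above, a Lagrangian disc $D\in\cW(X)$, and a proper module $M$ such that
\begin{itemize}
\item $M(D)$ has one dimensional cohomology, and
\item every Lagrangian immersion of a closed oriented manifold into $X$ is null-homologous.
\end{itemize}
Hence no $M^{\oplus r}$ with $r\geq1$ lies in the triangulated subcategory generated by closed, graded, immersed Lagrangians.
\end{theorem}

The last assertion uses only that the Euler characteristic of Floer cohomology is an intersection number, weighted by ranks.
It therefore holds for every version of immersed Floer theory, with bounding cochains and local systems of any rank.

\subsection{Method of proof}
A Lefschetz fibration on $X$ expresses a proper module as a brane on a union of thimbles.
The boundary of this brane lies in the fiber and represents the zero module there.
To close up the thimbles, we must show that such a brane is null-cobordant.
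We push it off the handles of the fiber one dimension at a time.
Each step needs a null-cobordism of a compactly supported simple sheaf on $\rr^m\times\rr$, with $m\leq n-1$.

We study the cobordism groups of such sheaves by cutting fronts into horizontal layers.
This compares the bordism groups $\Omega_m$ of graded Lagrangian immersions with Quillen's groups $K_m(\ff_2)$:
\[
\begin{array}{c|cccccc}
m&0&1&2&3&4&5\\ \hline
\Omega_m&\zz&0&0&\zz/3&0&\zz\\
K_m(\ff_2)&\zz&0&0&\zz/3&0&\zz/7
\end{array}
\]
We hit $\zz/3$ with a triple cover, and $\zz/7$ with a family of Morse functions that realizes a cyclotomic unit.
It follows that the cobordism groups vanish for $m\leq4$ and that the fifth is cyclic.
The link of a special Lagrangian cone shows that the fifth is infinite.

\subsection{Examples}
The links that we use are
\[
SU(3)/SO(3)\subset S^{11}\quad\text{and}\quad SU(6)/Sp(3)\subset S^{29}.
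\]
All their Reeb chords have degree at least $3$.
They thus satisfy the Legendrian form of the positivity condition of \cite{AB}, and their cones are unobstructed for degree reasons.
On the other hand, their Gauss maps are rationally essential.
The modules of Theorem \ref{thm:counter} are singular Lagrangians modeled on these cones.
For $n=6$, the singular Lagrangian is the suspension of $SU(3)/SO(3)$.

Theorem \ref{thm:low} also has consequences which do not mention immersions.
If $n=4$, then $\langle c_2(X),[L]\rangle=-\langle p_1(L),[L]\rangle$ is $-3$ times the signature of $L$.
Hence $\langle c_2(X),[M]\rangle$ is divisible by $3$ for every proper module with $\zz_2$ coefficients.

\subsection{Relation to previous works}
For surfaces, objects are classified by immersed curves with local systems \cite{HKK}.
For cotangent bundles, proper modules are complexes of local systems on the zero section.
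Extending work of Abouzaid and Smith \cite{AS}, the paper \cite{JKL} proves that immersed Lagrangians with local systems and bounding cochains generate the proper modules of a non-positively graded plumbing of dimension at least $6$.
Theorem \ref{thm:counter} shows that this does not extend to all Weinstein manifolds.
Joyce \cite{Jo} proposed that certain singular Lagrangians be added to the Fukaya category, and our examples show that they can be new objects.
The cones themselves are well known.
Haskins and Pacini \cite{HP} used bordism to obstruct special Lagrangian smoothings of cones of this kind.

Pan and Rutherford \cite{PR} proved that graded $\zz_2$ augmentations of Legendrian links in $\rr^3$ come from immersed fillings.
The case $m=1$ of Theorem \ref{thm:local} is the sheaf version of their result.
The model for Section \ref{sec:local} is the fibration of Waldhausen and of Igusa and Klein, which relates filtered acyclic complexes, stable homotopy and $K$-theory \cite{Wa,Ig}.
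These ideas were brought to Legendrians in \cite{EG,AI,AIS}.
Cutting at regular heights is the method of \cite{GMTW}.
The identification of Lagrangian bordism with a Thom spectrum is due to Eliashberg \cite{El}, and its low degree groups were computed by Audin \cite{Au}.

\subsection{Possible generalizations}
Over other fields the low $K$-groups no longer match $\Omega_*$, and local systems will be needed.
We do not know the first dimension in which a counterexample exists over $\cc$.
We also do not know when the immersions of Theorem \ref{thm:low} can be chosen to satisfy the positivity condition of \cite{AB}.

\subsection{Outline of paper}
Section \ref{sec:branes} collects the formal properties of branes.
Section \ref{sec:cones} constructs the counterexamples.
Section \ref{sec:local} computes the local cobordism groups, and Section \ref{sec:realization} deduces Theorems \ref{thm:low} and \ref{thm:six}.
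An appendix describes the classifying spaces used in Section \ref{sec:local}.

\section{Branes: formal properties}\label{sec:branes}
We need Definition \ref{dfn:brane} for a Weinstein sector $P$, possibly with corners, in place of $X$.
A \textit{neck} in $P$ is a closed subset $N\times T^*[-1,1]$ with the product Liouville form, where $N$ is a Weinstein manifold or sector.
A Legendrian $\Lambda\subset P\times\rr$ is \textit{collared} along the neck if it equals $\Lambda_0\times[-1,1]$ there.
We call $\Lambda_0\subset N\times\rr$ its \textit{slice}.

Legendrians in $P\times\rr$ are assumed to be compact and collared along $\partial P$.
The category $\cW(P\times\hh,\Lambda)$ is that of the sector obtained by attaching $T^*(\Lambda\times[0,1])$ along $\Lambda$ and rounding corners as in \cite{GPS2}.

\begin{proposition}\label{prop:formal}
The categories $\cQ(P,\Lambda)$ have the following properties.
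\begin{enumerate}
\item[(a)] A deformation of $P$ and an isotopy of $\Lambda$ induce an equivalence.
It preserves simplicity, commutes with $\tot$, and commutes with restriction to a subsector over which nothing moves.
\item[(b)] Suppose a neck divides $(P,\Lambda)$ into $(P_1,\Lambda_1)$ and $(P_2,\Lambda_2)$, with $\Lambda$ collared along it.
Then the category of the neck is $\cQ(N,\Lambda_0)$, and
\[
\cQ(P,\Lambda)\simeq\cQ(P_1,\Lambda_1)\times_{\cQ(N,\Lambda_0)}\cQ(P_2,\Lambda_2).
\]
The same holds for $\Prop\cW(P)$, compatibly with $\tot$.
Also $\cQ(P,\emptyset)=0$.
\item[(c)] Let $K\in\cW(P)$ be transverse to the Lagrangian projection $\iota:L\to P$ of $\Lambda$.
Then $(\tot F)(K)$ is an iterated cone of shifts of the values of $F$ on the linking discs at the points of $\iota^{-1}(K)$.
If $L$ is graded, with components $L_c$, then
\[
\chi\bigl((\tot F)(K)\bigr)=\sum_c r_c\,[L_c]\cdot K,
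\]
where $r_c$ is the Euler characteristic of $F$ on a linking disc of $L_c$.
\item[(d)] The modules represented by branes are closed under shifts and cones.
\item[(e)] If $k=\zz_2$, the lift of a closed, exact, graded, embedded Lagrangian in a Weinstein manifold carries a brane.
\item[(f)] Let $P=T^*B\times\cc^j$, with $B$ a compact manifold with boundary.
Then $\cQ(P,\Lambda)$ is the category of sheaves on $B\times\rr^j\times\rr$ with perfect stalks and microsupport at infinity in $\Lambda$, which vanish for $t\ll0$ and outside a compact subset of $\rr^j$.
Simple objects are simple sheaves, $\tot$ is restriction to $t\gg0$, and restriction to a neck over a hypersurface in $B$ is restriction of sheaves.
\end{enumerate}
\end{proposition}

\begin{proof}
These are consequences of the theorems of Ganatra, Pardon and Shende.
Part (a) is the deformation invariance of the wrapped category of a sector \cite[Section 1.1]{GPS2}.

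For (b), once $\Lambda$ is converted into boundary, the neck becomes the product of $T^*[-1,1]$ with the sector associated to $(N\times\hh,\Lambda_0)$.
The two sides form a Weinstein sectorial covering.
By descent \cite[Theorem 1.35]{GPS2}, the category of the union is the homotopy pushout of the categories of the pieces, and $\Prop$ turns pushouts into fiber products.
The K\"unneth and generation theorems \cite[Theorems 1.5 and 1.13]{GPS2} identify the category of the neck and give $\cW(P\times\hh)=0$.
All the functors are induced by inclusions, so they commute with $\tot$.

For (c), let $\gamma\subset\hh$ be the arc defining $\tot$.
Move one end of $\gamma$ across $\partial_\infty\hh$, so that $K\times\gamma$ becomes a zero object.
Its boundary crosses $\Lambda$ transversely, once for each point of $\iota^{-1}(K)$.
Each crossing changes the object by a cone with a linking disc \cite[Theorem 1.10]{GPS2}.
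The parity of the shift is the sign of the intersection.

For (d), translate one of two Legendrians $\Lambda_1,\Lambda_2$ in the $\rr$ direction until it lies above the other.
Divide $\hh$ into two half-planes, whose arcs at infinity contain the heights of $\Lambda_1$ and $\Lambda_2$, and a disc with three boundary arcs.
The category of this disc is that of the $A_2$ quiver.
By descent and K\"unneth, an object of $\cQ(P,\Lambda_1\amalg\Lambda_2)$ consists of objects $F_i\in\cQ(P,\Lambda_i)$ and an exact triangle having $\tot F_1$ and $\tot F_2$ as two of its vertices, up to shift.
The third vertex is the module it represents.
The direction of the morphism is determined by which Legendrian is on top, and we are free to choose this.

For (e), $(P\times\hh,\Lambda)$ is the Viterbo sector of a neighborhood of $L$.
The functor $\cW(T^*L)\to\cW(P\times\hh,\Lambda)$ is fully faithful \cite[Section 11.1]{GPS2}, and it takes fibers to linking discs.
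These generate, by the generation theorem and the proof of (c).
Take the rank one local system on $L$.

For (f), $P\times\hh$ is obtained from the cotangent bundle of $B\times D^j\times[-\infty,\infty]$ by removing the stops over $\partial D^j$ and over $-\infty$.
By \cite[Theorem 1.1]{GPS3}, proper modules over the partially wrapped category of a cotangent bundle are sheaves with perfect stalks and microsupport in the stop.
Fibers give stalks, linking discs give microstalks, and the equivalence is natural for open inclusions of the base.
Removing a stop imposes vanishing on its linking discs \cite[Theorem 1.20]{GPS2}, which here are fibers.
The stop is made subanalytic by a small isotopy, under which sheaf categories are also invariant \cite{GKS}.
\end{proof}

\section{Conical singularities}\label{sec:cones}
In this section we prove Theorem \ref{thm:counter}.

\subsection{Characteristic classes}
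Let $x_5,x_9\in H^*(U/O;\qq)$ be the primitive classes which transgress to $\ch_3,\ch_5$ in the fibration $U/O\to BO\to BU$.
We use the same symbols for their pullbacks under the Gauss map of a Legendrian in $\cc^m\times\rr$, or of the cone over a Legendrian in a sphere.
If $\iota:L\to X$ is a Lagrangian immersion, then $\iota^*TX\cong TL\otimes\cc$, so
\begin{equation}\label{eq:odd}
\iota^*\ch_3(X)=0,\qquad \iota^*\ch_5(X)=0.
\end{equation}

\begin{lemma}\label{lemma:transgression}
Let $E$ be a complex vector bundle on $Z_0\cup_AZ_1$, with a trivialization over $Z_0$ and a real structure over $Z_1$.
Let $g:A\to U/O$ be the resulting map and $\delta$ the Mayer--Vietoris coboundary.
Then $\ch_3(E)=\pm\delta g^*x_5$ and $\ch_5(E)=\pm\delta g^*x_9$.
\end{lemma}

\begin{proof}
The composite of the classifying map with $BU\to B(U/O)$ is null-homotopic on both pieces, and the two null-homotopies differ by $g$.
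So it factors through the suspension of $A$.
The classes $\ch_3,\ch_5$ are pulled back from classes on $B(U/O)$ which loop to $x_5,x_9$.
\end{proof}

\subsection{Two homogeneous Legendrians}
Let $G=SU(3)$ act on the symmetric $3\times3$ matrices, or let $G=SU(6)$ act on the skew-symmetric $6\times6$ matrices, by $v\mapsto gvg^T$.
Call the representation $\cc^N$, so that $N=6$ or $15$.
The orbits of the identity matrix and of the standard symplectic matrix are
\[
\Sigma^5=SU(3)/SO(3),\qquad \Sigma^{14}=SU(6)/Sp(3).
\]
Write $\Sigma=G/K$ for either one.
It is simply connected, has dimension $N-1$, and lies in a sphere.
For $v\in\Sigma$ and $\xi\in\mathfrak g$, the Liouville form on $\xi\cdot v$ is a multiple of $\operatorname{tr}(\xi vv^*)=\operatorname{tr}\xi=0$.
So $\Sigma$ is Legendrian.
Its cone has constant phase because $G$ acts through $SU(N)$.
The manifold $\Sigma^{14}$ is $4$-connected, hence spin.

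\begin{lemma}\label{lemma:gauss}
$\langle x_5,[\Sigma^5]\rangle\neq0$ and $\langle x_5x_9,[\Sigma^{14}]\rangle\neq0$.
\end{lemma}

\begin{proof}
The map $H^*(BG;\qq)\to H^*(BK;\qq)$ is onto.
Its kernel is generated by $\ch_3$ in the first case and by $\ch_3,\ch_5$ in the second.
Hence $H^*(G/K;\qq)$ is the exterior algebra on classes transgressing to these.

The tangent space of the cone at the base point is a $K$-invariant real form of $\cc^N$.
The Gauss map is the induced map from the fiber of $BK\to BG$ to the fiber of $BO\to BU$.
Modulo decomposables, $\ch_j$ of the symmetric or exterior square of $\cc^r$ is $(r\pm2^{j-1})\ch_j$.
The relevant coefficients are $7$ in the first case and $2,-10$ in the second.
So $x_5$ and $x_9$ pull back to generators.
\end{proof}

\begin{lemma}\label{lemma:positive}
Let $\Sigma=\Sigma^5$ and $k=\zz_2$, or let $\Sigma=\Sigma^{14}$ and $k$ be any field.
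Then $\cW(\cc^N,\Sigma)$ has a proper module whose value on the linking disc is $k$.
\end{lemma}

\begin{proof}
The linking disc generates.
By \cite[Theorems 1.1 and 1.2]{AE}, its endomorphism algebra is quasi-isomorphic to the Chekanov--Eliashberg algebra with loop space coefficients, which is generated by $C_*(\Omega\Sigma)$ and the Reeb chords.
(A spin structure is needed only for signs.)
It is enough to show that every chord has homological degree at least $2$.
The map which kills the chords and is the usual augmentation on $C_*(\Omega\Sigma)$ is then a map of dg algebras.

Choose an ellipsoidal contact form with Reeb flow $\operatorname{diag}(e^{ia_jT})$, where the $a_j$ are generic and close to $1$.
Perturb $\Sigma$ slightly to make the chords nondegenerate.
The determinant, respectively the Pfaffian, is a cubic with a constant nonzero value on the unperturbed $\Sigma$.
So every chord has $T\geq2\pi/3$, up to a small error.

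At the end of a chord, the transported tangent plane of the cone meets the tangent plane of the cone in the radial line.
Let $\alpha_1,\ldots,\alpha_{N-1}\in(0,\pi)$ be the remaining angles from the first plane to the second.
The degree of the chord is
\[
\frac1\pi\Bigl(T\sum_ja_j+\sum_i\alpha_i\Bigr)-1+\epsilon,
\]
where $\epsilon$ is the small difference of phases of the cone at the two ends.
This integer is at least $2N/3-1\geq3$.
\end{proof}

\subsection{The example in dimension 12}
Join two copies of the sector $(\cc^6,\Sigma^5)$ by $T^*(\Sigma^5\times[0,1])$.
Attach one end by the identity of $\Sigma^5$ and the other by complex conjugation.
The result is a Weinstein manifold $X$ which retracts onto the suspension $Z$ of $\Sigma^5$.
Thus $c_1(X)=0$ and $H_6(X;\zz)=\zz\cdot[Z]$.

Conjugation acts by $-1$ on the tangent space of $\Sigma^5$ at the identity matrix, so it reverses orientation.
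By Lemmas \ref{lemma:transgression} and \ref{lemma:gauss},
\[
\langle\ch_3(X),[Z]\rangle=\pm2\langle x_5,[\Sigma^5]\rangle\neq0.
\]
By \eqref{eq:odd}, every closed oriented immersed Lagrangian is null-homologous.

Since $\Sigma^5$ is simply connected, $C_*(\Omega\Sigma^5)$ has only one rank one module, up to shift.
So two copies of the module of Lemma \ref{lemma:positive} agree on the neck after a shift.
By descent they glue to a proper module $M$.
It has rank one on a cotangent fiber $D$ of the neck.

\subsection{The example in dimension 32}
Now let $\Sigma=\Sigma^{14}$, and let $\theta$ generate $H^1(S^1;\zz)$.
Integral multiples of $\theta$, $\theta x_5$ and $\theta x_9$ define a map
\[
S^1\times\Sigma\to K(\zz,1)\times K(\zz,6)\times K(\zz,10).
\]
The rational Pontryagin classes of the source vanish, and the target has no rational cohomology in degree $15$.
So the map has finite order in spin bordism.
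There is therefore a compact connected spin $16$-manifold $W$, bounded by a positive number of copies of $S^1\times\Sigma$, over which the three rational classes extend.

Form $X$ by attaching a copy of the sector $T^*S^1\times(\cc^{15},\Sigma)$ to $T^*W$ along each boundary component.
The standard complex volume forms of the pieces have constant phase along $S^1\times\Sigma$, so they glue.
The manifold $X$ retracts onto the union $Z$ of $W$ and the copies of $S^1\times\operatorname{Cone}(\Sigma)$, and $H_{16}(X;\zz)=\zz\cdot[Z]$.

Take a rank one module over $\cW(T^*W)$.
On each boundary component it is the product of a rank one local system on $S^1$ with the rank one module of $\Sigma$.
By Lemma \ref{lemma:positive} and descent it extends to a proper module $M$ on $X$.
This module has rank one on a fiber $D$ of $T^*W$.

The obstruction is now a Massey product $\langle\ch_3,\theta,\ch_5\rangle$, which we write out with differential forms.
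Let $\eta_5,\eta_9$ be closed forms on $\Sigma$ representing $x_5,x_9$.
Let $\rho$ be a function of the collar coordinate which is $0$ on the attached pieces and $1$ on $W$ away from the collar.
By Lemma \ref{lemma:transgression}, the forms $\gamma_6=d\rho\,\eta_5$ and $\gamma_{10}=d\rho\,\eta_9$ represent $\pm\ch_3$ and $\pm\ch_5$.
Let $\alpha$ be a closed $1$-form on $X$ extending the angular form on the collars.
Let $\beta_6,\beta_{10}$ be closed forms on $W$ equal to $\alpha\eta_5,\alpha\eta_9$ on the collars.
Then
\[
d(\rho\beta_6)=-\alpha\gamma_6,\qquad d(\rho\beta_{10})=-\alpha\gamma_{10}.
\]
Consider the closed form
\[
\nu=\gamma_6\,\rho\beta_{10}-\gamma_{10}\,\rho\beta_6=-2\rho\,d\rho\,\alpha\,\eta_5\eta_9.
\]
By Lemma \ref{lemma:gauss}, $\int_Z\nu\neq0$.
After pullback by a Lagrangian immersion, \eqref{eq:odd} gives $\gamma_6=d\mu_5$ and $\gamma_{10}=d\mu_9$, and then
\[
\nu=d\bigl(\mu_5\,\rho\beta_{10}-\mu_9\,\rho\beta_6+\alpha\,\mu_5\mu_9\bigr).
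\]
So every closed oriented immersed Lagrangian is null-homologous.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
The cases $n=6$ and $n=16$ have been proved.
For larger $n$, multiply $X$ by $T^*S^j$, $D$ by a fiber, and $M$ by the zero section.
The middle homology is generated by $[Z]\times[S^j]$.
It is detected by the product of $\ch_3$ or $[\nu]$ with the top class of $S^j$, and these products vanish on Lagrangian immersions by the same arguments.

Finally, the function $M'\mapsto\chi(M'(D))$ is additive in exact triangles.
It vanishes on closed graded immersed Lagrangians, by Proposition \ref{prop:formal}(c) or directly from the generators of the Floer complex.
Its value on $M^{\oplus r}$ is $\pm r$.
\end{proof}

\section{Cobordism of simple sheaves}\label{sec:local}
From now on $k=\zz_2=\ff_2$.
Identify $J^1U$ with the part $\tau<0$ of the cosphere bundle of $U\times\rr$, where $\tau$ is dual to the height $t$.
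The basic simple sheaf is then $k_{\{t>f\}}$.

\begin{definition}
A \textit{family} over a manifold $U$ is a Legendrian submanifold $\Lambda\subset J^1U$, proper over $U$, together with a sheaf $F$ on $U\times\rr$.
We require that $F$ has perfect stalks, vanishes for $t\ll0$, has microsupport at infinity $\Lambda$, and is simple along $\Lambda$.
Its \textit{total} is the local system of complexes $\tot F=F|_{t\gg0}$.
The family is \textit{acyclic} if its total is zero.
\end{definition}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:local}
Let $(\Lambda,F)$ be a compactly supported acyclic family over $\rr^m$.
Assume that $m\leq4$, or that $m=5$ and $\langle x_5,[\Lambda]\rangle=0$.
Then there is an acyclic family over $\rr^m\times\rr_u$, compactly supported in $\rr^m$, which is the pullback of $(\Lambda,F)$ for $u\leq0$ and is zero for $u\geq1$.
\end{theorem}

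\subsection{Operations on families}
We use three operations.

\textit{Restriction.}
Families pull back under submersions.
A family over $B\times\rr^N$ also restricts to a family over the graph of a generic map $B\to\rr^N$.
To see this, describe $\Lambda$ locally by generating functions.
Near two distinct points of $\Lambda$ with the same front projection, the difference of the generating functions has $0$ as a regular value.
By Sard's theorem, almost every translate of a given graph is transverse to the projections of these zero sets and of $\Lambda$.
The reduced Legendrian is then embedded, and the restricted sheaf is simple \cite[Section 7.5]{KS}.

\textit{Stacking.}
Suppose $\Lambda$ avoids the heights $a_0<\cdots<a_p$ and lies between $a_0$ and $a_p$.
The restrictions of $F$ to these heights form a filtered local system $0=V_0\to\cdots\to V_p$.
Between $a_{i-1}$ and $a_i$, the cone of the natural map $V_{i-1}\to F$ defines a family $F_i$, which we call a \textit{floor}.
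To give $F$ is equivalent to giving its floors, the filtered local system, and isomorphisms $\tot F_i\cong V_i/V_{i-1}$.
This follows by gluing along the heights $a_i$, since the morphisms from $F_i$ to the pullback of a local system $V$ are $\Hom(\tot F_i,V)$.
We write $\xi\oplus\xi'$ for the stack of two families with split filtration, $\xi'$ being on top.

\textit{Exchange.}
A splitting of the extension $V_{i+1}/V_{i-1}$ exhibits two adjacent floors as a direct sum of sheaves.
Translate one past the other with nonzero speed.
The trace is embedded, because the two floors have different momenta in the direction of the parameter.
We obtain a family over $U\times[0,1]$, with constant total, in which the floors change order.

Let $\cL(U)$ be the space of families with $0<t<1$ for which $\Lambda\to U$ has finite fibers.
Let $\cA(U)$ be the subspace of acyclic families.
Finiteness holds for generic $\Lambda$, since non-isolated critical points have infinite codimension.
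We rescale $t$ when needed.

These are sheaves of spaces, and we use the same letters for their classifying spaces (see Appendix \ref{sec:appendix}).
A homotopy between maps of such spaces will mean a homotopy on each finite complex.
The total is a map $\cL\to\cP$ to the space of perfect complexes over $k$.
Let $\cL_V$ be its fiber over $V$, so that $\cL_0=\cA$.
Stacking two loops over a torus shows that $\pi_1\cA$, based at the empty family, is abelian.

\begin{lemma}\label{lemma:fiber}
Let $\xi_0$ be a family over a point with total $V$.
The map $\cA\to\cL_V$, $w\mapsto\xi_0\oplus w$, has a homotopy inverse.
\end{lemma}

\begin{proof}
For $\xi\in\cL_V$, let $C(\xi)$ be the acyclic family with floors $\xi$ and $\xi_0[1]$, attached by the identity of $V$.
An acyclic family over a point is a sum of shifts of sheaves $k_{(a,b]}$, and these can be removed one at a time through cusps.
In particular $C(\xi_0)$ deforms to the empty family.
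By an exchange, $C(\xi_0\oplus w)$ deforms to $C(\xi_0)\oplus w$, and hence to $w$.

The other composite $\xi_0\oplus C(\xi)$ has floors $\xi_0,\xi,\xi_0[1]$.
The first two have total $V'\oplus V''$, where both summands are copies of $V$, and the third is attached along $V''$.
Let $\Delta$ be the diagonal.
Exchange the first two floors using the splitting $V'\oplus\Delta$, and exchange them again using $\Delta\oplus V''$.
Now the bottom floor $\xi_0$ has total $V''$.
The family has become the direct sum of $\xi$ and $C(\xi_0)$, with the given identification of its total with $V$.
It deforms to $\xi$ as before.
\end{proof}

The proof also shows that $\cA$ is connected.

\subsection{Comparison with algebraic $K$-theory}
Let $\cB(U)$ be the set of graded Legendrian submanifolds $\Lambda\subset J^1U$ which are proper over $U\times\rr$ and have discrete fibers over $U$.
The heights may be unbounded, and no sheaf is given.
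Over $\ff_2$ a simple microsheaf along $\Lambda$ has no nontrivial automorphisms, and to give one is the same as to give a grading \cite[Part X]{Gu}.

Define a semi-simplicial sheaf $\cE_\bullet$.
A section of $\cE_p$ consists of $\Lambda\in\cB(U)$, locally constant heights $a_0<\cdots<a_p$ avoided by $\Lambda$, and a family on $\Lambda\cap\{a_0<t<a_p\}$ inducing the given grading.
A face map forgets a height, together with the sheaf on the outer floor if that height is $a_0$ or $a_p$.

Let $\cK_p$ be the space of heights $a_0<\cdots<a_p$, with the discrete topology, together with a filtered perfect complex $0=V_0\to\cdots\to V_p$.
There is a map $\cE_\bullet\to\cK_\bullet$.
Write $\cE\to\cK$ for its realization.
Since $\cK_\bullet$ is Waldhausen's $S_\bullet$-construction unraveled over the ordered set $\rr$, we have $\pi_{i+1}\cK=K_i(\ff_2)$ \cite{Wa}.

\begin{lemma}\label{lemma:relative}
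If $\cA$ is $(m-1)$-connected, with $m\geq1$, then $H_m(\cA)$ is a quotient of $H_{m+2}(\cK,\cE)$.
\end{lemma}

\begin{proof}
Put $A=H_m(\cA)$.
By Lemma \ref{lemma:fiber}, each $\cL_V$ is $(m-1)$-connected and $H_m(\cL_V)\cong A$.
This isomorphism does not depend on $\xi_0$, because $\cL_V$ is connected.
It is therefore invariant under the automorphisms of $V$.

For fixed heights, the parts of $\Lambda$ below $a_0$ and above $a_p$ can be translated to infinity, so they contribute contractible factors.
By stacking, the fiber of $\cE_p\to\cK_p$ has the homology of $\prod_i\cL_{V_i/V_{i-1}}$.
Hence $H_q(\cK_p,\cE_p)$ vanishes for $q\leq m$ and for $p=0$, and
\[
H_{m+1}(\cK_p,\cE_p)=\bigoplus_{\pi_0\cK_p}A^p.
\]
The spectral sequence of the realization identifies $H_{m+2}(\cK,\cE)$ with the cokernel of
\[
d_0-d_1+d_2:\bigoplus_{\pi_0\cK_2}A^2\to\bigoplus_{\pi_0\cK_1}A.
\]
On the coefficients, $d_0$ and $d_2$ are the two projections.
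The map $d_1$ is the sum, since an acyclic floor can be moved to the top by exchanges.
So adding up the components defines a surjection from the cokernel to $A$.
\end{proof}

\begin{lemma}\label{lemma:scan}
The forgetful map $\cE\to\cB$ is a weak equivalence.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:classifying} we may work on stalks.
Fix a germ of $\Lambda$ over a point $y$, and let $T\subset\rr$ be the closed discrete set of its heights over $y$.
The fiber consists of chains $a_0<\cdots<a_p$ in $\rr\setminus T$, with a point in the space $S(a_0,a_p)$ of germs of sheaves.
This space depends only on the components of $\rr\setminus T$ containing $a_0$ and $a_p$.

It is contractible if $(a_0,a_p)$ contains at most one point of $T$.
Indeed, suppose that it contains just $t_0$.
Each of the finitely many germs of $\Lambda$ over $(y,t_0)$ has finite projection, and so carries a germ of a simple sheaf \cite[Section 10.2]{Gu}.
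After taking a cone with a constant sheaf, this germ vanishes below the front.
The direct sum, with suitable shifts, gives existence.
For uniqueness, note that any two such sheaves $F,F'$ have zero stalk at $(y,t_0)$.
Sato's triangle then gives
\[
\mathcal{H}om(F,F')_{(y,t_0)}\cong\bigoplus_q\mu hom(F,F')_q,
\]
where $q$ runs over the points of $\Lambda$ above $(y,t_0)$.
So microlocalization is fully faithful on these germs.

Filter the realization of the fiber by the number $d$ of points of $T$ in $(a_0,a_p)$.
The part $d\leq1$ is a linear chain of nerves of nonempty totally ordered sets, with intersections of the same kind.
It is contractible.

For $d\geq2$, let $J$ be a union of $d+1$ consecutive components of $\rr\setminus T$, and obtain $J',J''$ by omitting the first or the last.
We attach the product of the corresponding space $S$ with the pair of nerves $(NJ,NJ'\cup NJ'')$.
Since $J'\cap J''\neq\emptyset$, both members of this pair are contractible.
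So the whole fiber is contractible.
\end{proof}

\subsection{Lagrangian bordism}
Let $\Omega_j$ be the bordism group of closed oriented $j$-manifolds with a stable special unitary trivialization of the complexified tangent bundle.

\begin{lemma}\label{lemma:bordism}
The space $\cB$ is connected, and $\pi_{j+1}\cB$ embeds in $\Omega_j$.
The groups $\Omega_0,\ldots,\Omega_5$ are $\zz,0,0,\zz/3,0,\zz$.
\end{lemma}

\begin{proof}
Represent a map $S^{j+1}\to\cB$ by a Legendrian $\Lambda$ over $U=S^{j+1}\times\rr^N$.
The map $\Lambda\to U\times\rr$ is proper.
The transverse preimage of a copy of $S^{j+1}$, with its Gauss map and grading, gives a class in $\Omega_j$.
This defines a homomorphism.

A proper manifold over $S^{j+1}\times\rr^{N+1}$ is properly bordant to the product of such a slice with $\rr^{N+1}$.
So if the class vanishes, $\Lambda$ has a proper null-bordism over $U\times[0,1]\times\rr$.
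The stable structure on the null-bordism destabilizes, and makes it a formal Legendrian immersion into $J^1(U\times[0,1])$.
The relative $C^0$-dense h-principle \cite[Chapter 16]{EM} turns it into a proper graded Legendrian immersion.
Generically this is embedded and has discrete fibers, so it is a null-homotopy in $\cB$.
The same argument over a point shows that $\cB$ is connected.

The groups $\Omega_j$ are the homotopy groups of a Thom spectrum $\mathbf T$ over $SU/SO$.
At odd primes, $\mathbf T$ has one cell in each of the dimensions $0$ and $5$, and no others below dimension $9$.
This gives the stated groups at odd primes and rationally.

At the prime $2$, $H^*(SU/SO;\ff_2)$ is the exterior algebra on $w_2,w_3,\ldots$.
The Thom class $u:\mathbf T\to H\zz$ satisfies $Sq^iu=w_iu$ and $Sq^4Sq^2u=w_2w_4u$.
Thus $u^*$ is bijective in degrees at most $4$ and injective in degrees $5$ and $6$, and its cokernel in degree $5$ is spanned by $w_2w_3u$.
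So the mod $2$ cohomology of the cofiber of $u$ begins with one class in degree $6$.
Locally at $2$, therefore, $\Omega_1,\ldots,\Omega_4$ vanish and $\Omega_5$ is cyclic.
\end{proof}

\subsection{The classes of order 3 and 7}
\begin{lemma}\label{lemma:onto}
The map $\cE\to\cK$ is bijective on $\pi_i$ for $i\leq5$ and surjective on $\pi_6$.
\end{lemma}

\begin{proof}
By Quillen \cite{Qu}, the groups $K_0(\ff_2),\ldots,K_6(\ff_2)$ are
\[
\zz,\ 0,\ 0,\ \zz/3,\ 0,\ \zz/7,\ 0.
\]
By Lemmas \ref{lemma:scan} and \ref{lemma:bordism}, it is enough to prove surjectivity on $\pi_1$, $\pi_4$ and $\pi_6$.
A single horizontal sheet takes care of $\pi_1$.

Let $(\ell,r)$ be $(3,2)$ or $(7,3)$.
Both spaces have fundamental group $\zz$, and their homotopy groups in degrees $2,\ldots,2r-1$ are finite of order prime to $\ell$.
So $H_{2r}(-;\ff_\ell)$ is the group of coinvariants of $\pi_{2r}\otimes\ff_\ell$, and it suffices to prove surjectivity on this homology group.

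By \cite{Qu}, $H^{2r-1}(BGL(\ff_2);\ff_\ell)$ is generated by an additive class $e$.
Its restriction to $\ff_{2^r}^\times\subset GL_r(\ff_2)$ is $y(\beta y)^{r-1}$, where $y$ generates $H^1$ and $\beta$ is the Bockstein.
A family over $B$ gives a map from the suspension of $B$ to $\cE$.
The composite to $\cK$ is adjoint to the $K$-theory class of the total.
We therefore need only find a family on whose total $e$ is nonzero.

For $\ell=3$, let $B=S^3/(\zz/3)$, and push forward $k_{\{t>h\}}$ for a generic function $h$ on $S^3$.
The total is $\ff_2[\zz/3]=\ff_2\oplus\ff_4$, on which $e=y\beta y\neq0$.

For $\ell=7$, let $B=S^5/(\zz/7)$ and $R=\ff_2[g]/(g^7-1)$.
The same construction gives a family $\eta$ with total $R$.
For $j=1,3$, let $\xi_j$ have as its floors $\eta$, $\eta[1]$ and a horizontal sheet shifted by $2$, with filtered total the complex
\[
\ff_2\xrightarrow{\ 1+g+\cdots+g^6\ }R\xrightarrow{\ 1+g^j\ }R.
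\]
This is the Morse complex of an invariant function on the plane with one maximum, seven saddles and seven minima, where $g^j$ acts by rotation through $2\pi/7$.
Take the function to equal $|z|^2$ at infinity.
After a small perturbation on the associated plane bundle over $B$, it is a generating function for $\xi_j$.
A generic deformation to $|z|^2$ deforms $\xi_j$ to a single horizontal sheet.
In particular, $\xi_3$ deforms to $\xi_1$.

The element $c=1+g+g^2$ is a unit of $R$.
It satisfies $c(1+g)=1+g^3$, and it fixes $1+g+\cdots+g^6$.
In $\xi_1\oplus\eta[1]$, make the two floors $\eta[1]$ adjacent, and consider the identification of their combined total with $R^2[1]$.
Changing it by an upper unitriangular matrix does not change the family.
An exchange changes it by the transposition.
These matrices generate a group containing $\operatorname{diag}(c,c^{-1})$.
So $\xi_1\oplus\eta[1]$ deforms to $\xi_3\oplus\eta[1]$, in a way that acts by $c^{\pm1}$ on the homology group $R$ of the total.

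Follow this by the deformation from $\xi_3$ to $\xi_1$.
We obtain a family over $B\times S^1$.
Its total has homology $\ff_2$ in degree $0$ and $R$ in degree $1$, with monodromy $c^{\pm1}$ around $S^1$.

Let $\zeta\in\ff_8$ satisfy $\zeta^3=1+\zeta$.
Then $R\cong\ff_2\times\ff_8\times\ff_8$, with $g\mapsto(1,\zeta,\zeta^{-1})$ and $c\mapsto(1,\zeta^5,\zeta^3)$.
For a suitable generator $\theta$ of $H^1(S^1)$,
\[
e(R)=(y+5\theta)(\beta y)^2+(-y+3\theta)(\beta y)^2=\theta(\beta y)^2,
\]
which is nonzero in $H^5(B\times S^1;\ff_7)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The pair $(\cK,\cE)$ is $6$-connected by Lemma \ref{lemma:onto}.
The space $\cA$ is connected and has abelian fundamental group.
By Lemma \ref{lemma:relative}, the Hurewicz theorem and induction, $\cA$ is $4$-connected.

Moreover, $\pi_5\cA$ is a quotient of $H_7(\cK,\cE)$, and hence of $\pi_7(\cK,\cE)$.
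Since $K_6(\ff_2)=0$, the latter group embeds in $\pi_6\cE\subset\zz$.
So $\pi_5\cA$ is cyclic.
Evaluation of $x_5$ is a homomorphism $\pi_5\cA\to\qq$.
To see that it is nonzero, isotope $\Sigma^5$ into $\cc^5\times\rr\subset S^{11}$.
The sector $\cc^5\times\hh$ is $\cc^6$ with an additional stop, so the module of Lemma \ref{lemma:positive} pulls back to a simple object of $\cQ(\cc^5,\Sigma^5)$.
By Proposition \ref{prop:formal}(f) this is a compactly supported family, and $x_5$ is nonzero on it by Lemma \ref{lemma:gauss}.
A nonzero homomorphism from a cyclic group to $\qq$ is injective.

Now let $(\Lambda,F)$ be as in the statement.
After rescaling $t$ and applying a small Legendrian isotopy, which $F$ follows by \cite{GKS}, it is a section of $\cA$ over $S^m$ that is empty over a hemisphere.
We have shown that its classifying map is null-homotopic.
By Lemma \ref{lemma:classifying}, it extends over a thickening of $D^{m+1}$.
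Restrict to a generic graph which is zero near the boundary.
Regard $D^{m+1}$ as a half-ball in $\rr^m\times[0,1)$ whose curved face is the empty hemisphere, and extend by zero.
\end{proof}

\section{Realization of proper modules}\label{sec:realization}
A \textit{cobordism} between two branes in a Weinstein manifold $P$ is a brane in $P\times T^*[0,1]$ having them as its slices at the two ends.
By Proposition \ref{prop:formal}(b), cobordisms can be composed, and cobordant branes represent isomorphic modules.
The trace of a Legendrian isotopy is isotopic to a product relative to its initial end.
By Proposition \ref{prop:formal}(a), it therefore carries a cobordism starting at any given brane.

\subsection{Branes representing zero}
\begin{proposition}\label{prop:null}
Let $Y$ be a connected Weinstein manifold, and let $P=Y\times\cc^j$ have dimension $2m\leq10$.
Let $(\Lambda,F)$ be a brane in $P$ with $\tot F=0$.
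Then either $(\Lambda,F)$ is cobordant to the empty brane, or $m=5$ and it is cobordant to a brane which lies over a Darboux ball and on which $x_5$ evaluates nontrivially.
\end{proposition}

\begin{proof}
We use induction on $i=\frac12\dim Y$.
For $i=0$ the statement is Theorem \ref{thm:local} combined with Proposition \ref{prop:formal}(f).

Let $i>0$, so that $j\leq4$.
Choose a handle decomposition of $Y$ with one $0$-handle.
Each critical handle is a sector $T^*D$, with $D$ an $i$-disc, joined to the rest of $Y$ by a neck.
We carry out the first two steps below for each such handle.

The first step is to make $\Lambda$ a product over $D$.
Over the handle, $\Lambda$ is a Legendrian in $J^1(D\times\rr^j)$.
Near a generic point $y_0\in D$ it is the trace of a family of closed embedded Legendrians in $J^1\rr^j$, by the transversality argument for restriction in Section \ref{sec:local}.
Reparametrize this family by maps $D\to D$ which are the identity outside a small ball, starting with the identity and ending with a map that is constant near $y_0$.
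This is a Legendrian isotopy.

After shrinking $D$, the Legendrian is a product over $D$.
By Proposition \ref{prop:formal}(f), the brane there is the pullback of a compactly supported family $F_D$ over $\rr^j$.
This family is acyclic because $\tot F=0$.

The second step is to remove $\Lambda$ from the center of the handle.
Let $G$ be the null-cobordism of $F_D$ over $\rr^j\times\rr_u$ given by Theorem \ref{thm:local}.
Start with the product brane in $P\times T^*[0,2]$, and write $s$ for the coordinate on $[0,2]$.
Choose a smooth ball $B$ around $(y_0,1)$ in the interior of $D\times[0,2]$.
Choose a function $u:B\to\rr$ such that
\begin{itemize}
\item $u<0$ near $\partial B$, and $u>1$ near $(y_0,1)$,
\item $u$ has no critical values in $[0,1]$, and
\item $u$ is independent of $s$ near $s=1$.
\end{itemize}
The pullback $u^*G$ is a brane in $T^*B\times\cc^j$ which agrees with the product brane near $\partial B$.
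By Proposition \ref{prop:formal}(b), we may substitute it for the product brane over $B$.
Restricting the result to $0\leq s\leq1$ gives a cobordism from $(\Lambda,F)$ to a brane that is empty over a disc around $y_0$.

The third step is to apply the induction hypothesis.
We now have a brane $(\Lambda',F')$ in $Y^\circ\times\cc^j$, where $Y^\circ$ is the sector obtained from $Y$ by deleting the cotangent bundles of small discs in the critical handles.
We may assume that $\Lambda'$ misses a collar of $\partial Y^\circ$.
Cap each boundary component of $Y^\circ$ with $T^*S^{i-1}\times\hh$.
The result is the completion $Y_0$ of the subcritical part of $Y$.
By Proposition \ref{prop:formal}(b), branes and cobordisms lying over the interior of $Y^\circ$ are the same whether they are regarded in $Y$ or in $Y_0$.

By Cieliebak's theorem \cite[Theorem 14.16]{CE}, $Y_0$ is deformation equivalent to $Y'\times\cc$ with $Y'$ connected and Weinstein.
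In particular $F'$ represents zero in $Y_0\times\cc^j$, and the induction hypothesis gives a cobordism there.

It remains to move this cobordism off the caps.
A compactly supported Hamiltonian isotopy of the union of $\hh$ and its collar pushes any given compact subset into the collar.
Its product with the identity of the other factors fixes $\Lambda'$.
It moves the cobordism, and the Darboux ball if there is one, into the region over $Y^\circ$.
By Proposition \ref{prop:formal}(a), we obtain the required cobordism in $P$.
\end{proof}

\subsection{Closing up the thimbles}
\begin{proof}[Proof of Theorems \ref{thm:low} and \ref{thm:six}]
By Giroux and Pardon \cite{GP}, after a deformation $X$ is the total space of a Lefschetz fibration over $\cc$ with Weinstein fiber $Y$.
The fiber is connected because $n\geq2$.
Put the critical values on the imaginary axis.
A neck over the line $\mathrm{Re}=1$ divides $X$ into a sector $X_1$ containing the critical points and a copy of $Y\times\hh$.
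By descent, $\Prop\cW(X)$ is the full subcategory of $\Prop\cW(X_1)$ consisting of the modules whose restriction to $Y$ is zero.

The thimbles $D_1,\ldots,D_r$ running to the left generate $\cW(X_1)$ \cite[Corollary 1.17]{GPS2}, and they form an exceptional collection \cite{Se}.
So $\Prop\cW(X_1)$ is generated under shifts and cones by the simple modules $M_a$.
Up to shift, $M_a$ is characterized by having rank one on $D_a$ and vanishing on the other $D_b$.

Let $\Delta_a\subset X_1$ be the thimble running to the right from the $a$th critical point, with its path bent so that it is collared at the boundary.
Its double is an embedded Lagrangian sphere in the double of $X_1$.
By Proposition \ref{prop:formal}(e) this sphere carries a brane, which restricts to a brane on $\Delta_a$.
The thimble $\Delta_a$ meets $D_a$ transversely in one point and misses the other $D_b$.
By Proposition \ref{prop:formal}(c), the brane represents a shift of $M_a$.
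By Proposition \ref{prop:formal}(d), every proper $\cW(X_1)$-module is represented by a brane in $X_1$.

Now let $M\in\Prop\cW(X)$, and represent its restriction to $X_1$ by a brane.
The slice of this brane in $Y$ represents zero, so Proposition \ref{prop:null} applies with $m=n-1$.
If the slice is cobordant to the empty brane, attach the cobordism in the collar of $Y\times\hh$ and extend by zero.
This gives a brane on a closed Legendrian in $X\times\rr$.
The module it represents agrees with $M$ on $X_1$, and hence is isomorphic to $M$.
This proves Theorem \ref{thm:low}.

Let $n=6$, and suppose that the second alternative of Proposition \ref{prop:null} occurs.
Attaching the cobordism gives a compact graded immersed Lagrangian in $X$ whose boundary $\Lambda'$ lies in a Darboux ball, with $\langle x_5,[\Lambda']\rangle\neq0$.
Add the cone on this boundary inside the ball.
By Proposition \ref{prop:formal}(c), the resulting cycle has the same intersection numbers with the $D_a$ as $[M]$.
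The $D_a$ are the cocores of the handles attached to the subcritical manifold $Y\times\cc$, so the cycle represents $[M]$.
Since $c_1(X)=0$, Lemma \ref{lemma:transgression} gives
\[
\langle c_3(X),[M]\rangle=2\langle\ch_3(X),[M]\rangle=\pm2\langle x_5,[\Lambda']\rangle\neq0.
\]
So if $\langle c_3(X),[M]\rangle=0$, the first alternative holds and $M$ is represented by a brane.
Conversely, if $M$ is represented by a brane on $L$, then $[M]=[L]$ by Proposition \ref{prop:formal}(c), and $\langle c_3(X),[L]\rangle=0$ by \eqref{eq:odd}.
\end{proof}

\appendix

\section{Classifying spaces}\label{sec:appendix}
Families of Legendrians pull back under submersions but not under all smooth maps.
This appendix explains how to form their classifying spaces nonetheless.

Let $\cG$ be a sheaf of spaces on the category of manifolds and submersions.
Let $\widetilde\cG$ be the sheaf, on manifolds and all smooth maps, associated to
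\[
B\mapsto\operatorname*{colim}_N\coprod_{\phi\in C^\infty(B,\rr^N)}\Gamma\bigl(B,\phi^{-1}(\cG|_{\rr^N})\bigr).
\]
The transition maps pull back along the projections $\rr^{N+1}\to\rr^N$.
The classifying space $|\cG|$ is the realization of $\widetilde\cG(\Delta^\bullet)$.
By \cite{BBP}, homotopy classes of maps $B\to|\cG|$ are concordance classes of sections of $\widetilde\cG$ over $B$, and realization is left adjoint to the constant sheaf functor.

\begin{lemma}\label{lemma:classifying}
The classifying space has the following properties.
\begin{enumerate}
\item[(a)] A section of $\cG$ over $U$ gives a homotopy class $U\to|\cG|$, naturally under submersions.
\item[(b)] For compact $B$, every map $B\to|\cG|$ arises, up to homotopy, from a section over a tubular neighborhood of $B\times0$ in some $B\times\rr^N$.
Suppose the map on $\partial B$ comes from a section $s$ over $\partial B$.
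Then near $\partial B$ the section can be taken to be a pullback of $s$, by a submersion which is the collar projection along $B\times0$.
\item[(c)] The functor $|-|$ preserves colimits computed on stalks, and fibers of maps to constant sheaves.
The map $|\cG\times\cG'|\to|\cG|\times|\cG'|$ has a homotopy inverse on finite complexes, so it is an isomorphism on homology.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), embed $U$ in a Euclidean space and pull the section back to a tubular neighborhood.
To prove independence of choices and naturality, let $q:O\to\rr^N$ be a submersion from an open subset of a Euclidean space, and let $\psi:B\to O$ be smooth.
We claim that $(\psi,q^*\sigma)$ is concordant to $(q\psi,\sigma)$.
For a cutoff function $\kappa$, the map
\[
(v,w,s)\mapsto(1-\kappa(s))v+\kappa(s)q(w)
\]
is a submersion $\rr^N\times O\times\rr\to\rr^N$.
Pull $\sigma$ back by it, and restrict along $(q\psi,\psi,s)$.
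This gives a concordance from $(q\psi,\sigma)$ to $(\psi,q^*\sigma)$ with its coordinates shifted.
After stabilizing, the shift may be by any large amount, and the case where $q$ is the identity undoes it.

For (b), a map is represented by a pair $(\phi,\sigma)$.
Using a collar, we may take this pair to be the one defined by $s$ near $\partial B$.
Pull $\sigma$ back along the submersion $(b,v)\mapsto\phi(b)+v$.
The result is a germ of a section along $B\times0$.

For (c), the stalks of $\widetilde\cG$ are filtered colimits of disjoint unions of stalks of $\cG$, and realization is a left adjoint.
This proves the claim about colimits.
A constant sheaf gives a constant simplicial space, and realization commutes with taking fibers over a constant base.
Finally, send a pair of sections $(\phi,\sigma)$ and $(\phi',\sigma')$ to $((\phi,\phi'),\mathrm{pr}_1^*\sigma,\mathrm{pr}_2^*\sigma')$.
The concordances constructed in (a) show that this is the required inverse at each finite stage.
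\end{proof}

\end{document}
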